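\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\iv}[1]{\llbracket #1\rrbracket}

\title{\large\bf A L\'EVY--KHINTCHINE CLASSIFICATION OF KPZ SCALING LIMITS IN INHOMOGENEOUS SPACE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the scaling limits of the zero-range process in inhomogeneous space. This is the system on the left edge of the push-block dynamics studied by Assiotis, and it is equivalent to TASEP with particle-dependent rates. No structure is imposed on the environment. The limits are indexed by a number $\tau\ge0$ and a sequence $\beta_1\ge\beta_2\ge\dots\ge0$ with $\sum\beta_i^3<\infty$. They form a commutative semigroup, and a formula of L\'evy--Khintchine type tells them apart. The directed landscape appears if and only if a Lindeberg condition holds. We deduce convergence to the KPZ fixed point from general initial conditions, in every bounded environment and at every current below the infimum of the rates. In i.i.d.\ environments at the critical current we find a new family of self-similar limits, the $\alpha$-stable landscapes, $0<\alpha<3$. For these the KPZ scaling $1:2:3$ is replaced by $1:2:\alpha$.
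\end{abstract}

\tableofcontents

\section{Introduction}

This paper studies the fluctuations of a particle system whose jump rates vary from site to site in an arbitrary way. Assiotis \cite{As} constructed integrable dynamics on interlacing arrays in such an environment, and found the transition kernels of the one-dimensional systems at the edges of the array. He presented this as a first step towards a theory of general initial conditions like the one that produced the KPZ fixed point \cite{MQR}. The underlying question is whether the KPZ fixed point and the directed landscape \cite{DOV} survive in inhomogeneous space, and what replaces them when they do not. We answer both parts for the continuous-time system on the left edge.

The answer resembles the limit theory for sums of independent random variables. Each site has a strength, namely its mean occupation in equilibrium. Sites of negligible strength combine into the directed landscape, which plays the role of the Gaussian component. Every other site survives as a Brownian line, which plays the role of a jump. Infinitely many lines may survive. Their strengths need only be cube-summable, because both a vertical and a horizontal compensation are available.

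Our main contributions are the following.
\begin{itemize}
\item We construct the limits and show that there are no others (Theorem \ref{main}). Convergence holds jointly for several input data and for the passage times themselves.
\item We give a necessary and sufficient condition for convergence to the directed landscape (Corollary \ref{lind}).
\item For i.i.d.\ rates with a power law at the bottom of their support, we find the scaling limit at the condensation threshold for every value of the exponent (Theorem \ref{random}). When the exponent is below $3$, the limit lies outside the KPZ class.
\item We prove convergence to the KPZ fixed point from general initial configurations, in environments that need not even have a law of large numbers (Theorem \ref{initial}).
\end{itemize}

\section{Models and results}

\subsection{General notation and terminology}

The environment is a sequence of rates $a_x>0$. Let $\mathsf P_x$ be independent Poisson processes on $\R$ of rates $a_x$, called the clocks. At each point of $\mathsf P_x$ one particle, if there is one, moves from $x$ to $x+1$. A \emph{block} is a finite interval of sites $I=\iv{x,y}$. Its passage times are
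\[
d_I(s,t)=\min\Big\{\sum_{k\in I}\mathsf P_k(t_{k-1},t_k]\ :\ s=t_{x-1}\le t_x\le\dots\le t_y=t\Big\},
\]
with $d_I(s,t)=\infty$ for $s>t$.

Suppose that the initial occupations are $\eta_k$, and that $A(s)$ particles enter the block during $(0,s]$. By induction on $|I|$, the number that leave it during $(0,t]$ is
\begin{equation}\label{var}
D(t)=\min\Big\{\sum_{k\in I}\eta_k+\min_{0\le s\le t}\big[A(s)+d_I(s,t)\big],\ \min_{j\in I}\Big[\sum_{j<k\le y}\eta_k+d_{\iv{j,y}}(0,t)\Big]\Big\}.
\end{equation}
For the fully-packed array of \cite{As} this gives $\#\{n:\mathsf X_1^{(n)}(t)>y\}=d_{\iv{0,y}}(0,t)$ in distribution, jointly in $y$ and $t$.

A \emph{kernel} $\cK:\R^2\to[-\infty,\infty)$ acts on functions by
\[
\cK f(v)=\sup_u\,[f(u)+\cK(u,v)].
\]
In a product $\cK'\cK$ the kernel $\cK$ acts first. We write $\cL$ for the directed landscape and $\cL_\tau(u,v)=\cL(u,0;v,\tau)$, with $\cL_0$ the identity. Brownian motions are two-sided and have variance $2$.

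Let $\mathcal U$ be the set of continuous $f:\R\to\R$ with $\limsup_{|u|\to\infty}f(u)/|u|\le0$. We call random functions $f_n$ \emph{tame} if, for all $R,\epsilon>0$, the quantities
\[
\sup_{|u|\le R}|f_n(u)|\qquad\text{and}\qquad\sup_u\,(f_n(u)-\epsilon|u|)_+
\]
are bounded in probability as $n\to\infty$. We write $f_n\Rightarrow f$ if $f_n$ is tame and converges in distribution, locally uniformly, to a continuous $f$. In that case $f\in\mathcal U$ almost surely.

\subsection{The classification}

\begin{defn}
Fix a block $I$, a current $0<\rho<\min_I a_x$ and a scale $L>0$. Put
\[
q_x=\frac{\rho}{a_x-\rho},\qquad b_x=\frac{q_x}{L},\qquad \theta_x=b_x^3+\frac{b_x^2}{L},
\]
\[
M_I=\sum_{x\in I}q_x,\qquad T_I=\sum_{x\in I}\frac{a_x}{(a_x-\rho)^2},\qquad \Theta_I=\sum_{x\in I}\theta_x.
\]
The rescaled passage times form the kernel
\[
\cS_I(u,v)=\frac{\rho(t-s)-M_I-d_I(s,t)}{L},\qquad s=\frac{2L^2u}{\rho},\quad t=T_I+\frac{2L^2v}{\rho}.
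\]
\end{defn}

Here $M_I$ is the mean number of particles in the block at current $\rho$, and $T_I$ is the time a characteristic takes to cross it. The operator $\cS_I$ sends the rescaled arrival process $(\rho s-A(s))/L$ to the rescaled departure process.

Suppose that $J$ follows $I$, and shift the clocks of $J$ by $T_I$. Then $\cS_{I\cup J}=\cS_J\cS_I$, and the two factors are independent.

\begin{defn}
Let $\Omega$ be the set of $\omega=(\tau;\beta)$ with $\tau\ge0$, $\beta_1\ge\beta_2\ge\dots\ge0$ and $\sum\beta_i^3<\infty$. Take Brownian motions $B_i$, independent of each other and of $\cL$. Define the \emph{Brownian lines}
\[
\ell_i(u,v)=B_i(v+\beta_i^2/2)-B_i(u)-\frac{2(v-u)}{\beta_i}-2\beta_i\qquad\text{for } u\le v+\beta_i^2/2,
\]
with $\ell_i=-\infty$ otherwise. If $\beta_i=0$, let $\ell_i$ be the identity. For $f\in\mathcal U$ set
\begin{equation}\label{def}
\cS^\omega f=\lim_{K\to\infty}\ell_1\ell_2\cdots\ell_K\,\cL_\tau f.\end{equation}
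Let $\mathbb D_\omega=\R^2$ if $\tau>0$, and $\mathbb D_\omega=\{(u,v):v-u>-\frac12\sum\beta_i^2\}$ if $\tau=0$.
\end{defn}

Now take any sequence of environments, blocks and currents, with scales $L=L_n\to\infty$. Write $\cS_n$ and $\Theta_n$ for the corresponding objects. Let $b^{(n)}_1\ge b^{(n)}_2\ge\dotsb$ be the ordered strengths $b_x$, padded with zeros. The following is our main result.

\begin{thm}\label{main}
For every $\omega\in\Omega$, the limit \eqref{def} exists locally uniformly in probability and belongs to $\mathcal U$. Suppose that
\begin{equation}\label{par}
b_i^{(n)}\to\beta_i\ \text{ for every } i,\qquad \Theta_n\to\tau+\sum_i\beta_i^3.
\end{equation}
\begin{enumerate}
\item Let $f_n^j\Rightarrow f^j$ jointly for $j=1,\dots,k$, with these functions independent of the clocks of the block. Then $\cS_nf_n^j\Rightarrow\cS^\omega f^j$, jointly in $j$ and with the inputs.
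\item Let $\omega\ne0$. Jointly with the above, $\cS_n$ converges in distribution, locally uniformly on $\mathbb D_\omega$, to a continuous function. This function is
\[
\cS^\omega(u,v)=\lim_{\Lambda\to\infty}\cS^\omega(-\Lambda|\cdot-u|)(v).
\]
\item Let $f_w(u)=B(u)-2w\max(u,0)$, where $B$ is an independent Brownian motion. For all small $w>0$,
\begin{equation}\label{LK}
\log\E\,e^{w\,\cS^\omega f_w(0)}=\frac{\tau w^3}{3}-\sum_i\Big[\log(1-\beta_iw)+\beta_iw+\frac{\beta_i^2w^2}{2}\Big].
\end{equation}
In particular, different $\omega$ give different laws.
\end{enumerate}
\end{thm}

\begin{rmk}
The theorem lists all the limits, because any sequence with $\Theta_n$ bounded has a subsequence satisfying \eqref{par}. The bound on $\Theta_n$ is only a normalisation. Given a block and a time $t>\sum_I a_x^{-1}$, there is a unique $\rho$ with $T_I=t$, and the choice $L^3=\sum_I q_x^2(1+q_x)$ makes $\Theta_I=1$. So the theorem applies in every direction, provided that this $L$ diverges.
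\end{rmk}

\begin{cor}\label{lind}
Suppose that $\Theta_n\to\tau>0$. Then $\cS_n$ converges in distribution to $\cL_\tau$, locally uniformly on $\R^2$, if and only if $\max_x b_x\to0$.
\end{cor}

\begin{rmk}\label{semi}
Every $\omega$ occurs. Take $\rho=1$ and $L=n^2$, and choose rates so that the strengths are the nonzero terms among $\beta_1,\dots,\beta_n$ together with $\lfloor\tau n^3\rfloor$ copies of $1/n$.

Applied successively to consecutive blocks, the theorem gives joint convergence across finitely many of them. It also shows that a product of independent copies of $\cS^\omega$ and $\cS^{\omega'}$ has the law of $\cS^{(\tau+\tau';\,\beta\cup\beta')}$. By Brownian scaling,
\[
c\,\cS^{(\tau;\beta)}(c^{-2}\cdot,c^{-2}\cdot)\overset{d}{=}\cS^{(c^3\tau;\,c\beta)}.
\]
By Proposition \ref{burke}, every $\cS^\omega$ preserves the law of Brownian motion modulo additive constants.
\end{rmk}

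\subsection{Random environments and stable landscapes}

\begin{defn}
Let $0<\alpha<3$. Let $\Pi$ be a Poisson process on $\R\times(0,\infty)$ with intensity $dt\,\alpha\beta^{-\alpha-1}d\beta$. The \emph{$\alpha$-stable landscape} is the family of random operators $\cL^\alpha_{s,t}$, $s<t$, with the following finite-dimensional laws.
\begin{itemize}
\item Given $\Pi$, the operator $\cL^\alpha_{s,t}$ has the law of $\cS^{(0;\beta)}$, where $\beta$ lists the marks of $\Pi$ in the time interval $[s,t)$.
\item Given $\Pi$, the operators of disjoint intervals are independent, and $\cL^\alpha_{r,t}=\cL^\alpha_{s,t}\cL^\alpha_{r,s}$ for $r<s<t$.
\end{itemize}
\end{defn}

The marks in a bounded interval are cube-summable because $\alpha<3$. The definition is consistent by Remark \ref{semi}. The same remark gives
\[
\cL^\alpha_{0,c^\alpha t}\overset{d}{=}c\,\cL^\alpha_{0,t}(c^{-2}\cdot,c^{-2}\cdot).
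\]
Thus $t\mapsto\cL^\alpha_{0,t}f$ is a time-homogeneous Markov process that preserves Brownian motion and is self-similar with exponents $1:2:\alpha$. Its dynamic exponent is $\alpha/2$, in place of the KPZ value $3/2$. Its kernel is finite on all of $\R^2$ when $\alpha\ge2$.

\begin{thm}\label{random}
Let the $a_x$ be i.i.d., with $a_0>a_*>0$ almost surely and
\[
\Pb(a_0\le a_*+\epsilon)\sim c\,\epsilon^\alpha\qquad\text{as }\epsilon\downarrow0.
\]
Take the critical current $\rho=a_*$. Fix $0\le t_0<\dots<t_k$ and consider the consecutive blocks $[t_{j-1}N,t_jN)\cap\mathbb Z$. As $N\to\infty$, their kernels converge jointly, in the sense of Theorem \ref{main}, as follows.
\begin{enumerate}
\item If $\alpha>3$ and $L^3=N\,\E[q_0^2(1+q_0)]$, the limits are $\cL(\cdot,t_{j-1};\cdot,t_j)$, for almost every environment.
\item If $\alpha=3$ and $L^3=c\,a_*^3N\log N$, the limits are the same, in probability with respect to the environment.
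\item If $\alpha<3$ and $L=a_*(cN)^{1/\alpha}$, the limits are $\cL^\alpha_{t_{j-1},t_j}$. More precisely, the conditional law given the environment converges in distribution to the conditional law given $\Pi$.
\end{enumerate}
\end{thm}

\begin{rmk}
For $2<\alpha<3$ the crossing time $T_I$ is of order $N$. Along the critical characteristic, the quenched current fluctuations at time $t$ therefore have size $t^{1/\alpha}$. They are correlated over times of order $t^{2/\alpha}$.
\end{rmk}

\subsection{General initial condition}

Here the process runs on $\mathbb Z$. The rates are bounded, and $0<\rho<\inf_x a_x$ is fixed. Let $M(x)$, $T(x)$ and $\Theta(x)$ be the quantities above for the block $\iv{0,x-1}$. For $x<0$ they are minus the quantities for $\iv{x,-1}$.

The height function satisfies $h(0,0)=0$ and $h(x+1,t)-h(x,t)=\eta_x(t)$. The value $h(x,\cdot)$ drops by one whenever a particle jumps from $x-1$ to $x$. Put
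\[
\bar h(x,t)=\frac{h(x,t)-M(x)+\rho t}{L},\qquad u(x,t)=\frac{\rho\,(t-T(x))}{2L^2}.
\]
The initial configuration may depend on $L$ and is independent of the clocks. Let $f_L$ be the piecewise linear function with $f_L(u(x,0))=\bar h(x,0)$.

\begin{thm}\label{initial}
Suppose that $f_L\Rightarrow f$ as $L\to\infty$. Let $(y_j,t_j)$, $j=1,\dots,k$, be space-time points with $\Theta(y_j)\to\tau_j>0$ and $u(y_j,t_j)\to v_j$. Then
\[
\big(\bar h(y_j,t_j)\big)_{j\le k}\ \overset{d}{\longrightarrow}\ \Big(\sup_u\,[f(u)+\cL(u,0;v_j,\tau_j)]\Big)_{j\le k}.
\]
\end{thm}

By \cite{NQR}, the right-hand side is the KPZ fixed point started from $f$. The environment enters only through the changes of coordinates $M$, $T$ and $\Theta$.

\subsection{Relation to previous works, ideas and techniques}

The condensation transition in this model was found in \cite{BFL,Ev,KF}. Scaling arguments for it are reviewed in \cite{Kr}.

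One-point limits in inhomogeneous environments go back to Gravner, Tracy and Widom \cite{GTW}; see also \cite{ElK,KPS,Pe}. Finitely many strong sites deform the Airy process \cite{BBP,BP}, and \cite{Di} constructs deformed line ensembles with summable sequences of parameters. Exact formulae with inhomogeneous rates, for several times or for general initial data, appear in \cite{JR,BLSZ,MR}. The conditioning problem raised in \cite{As} was solved in \cite{AN}; it concerns a fixed number of walks.

Convergence to the directed landscape in homogeneous integrable models is due to \cite{DOV,DV}. We know of no earlier classification of the limits, and of no earlier appearance of the stable landscapes. The space $\Omega$ is reminiscent of the parameters of Olshanski and Vershik \cite{OV}, with cubes in place of squares.

Our proof has three ingredients.
\begin{itemize}
\item The sites of a block can be reordered without changing the law of the passage times. For departure processes this is Weber's theorem \cite{We}. It lets us separate the sites according to their strength.
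\item We prove estimates that depend on the block only through $\Theta_I$. They show that a block with small $\Theta_I$ acts almost as the identity. The starting point is an exponential identity of Rains \cite{Ra}, in the coupling form of Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS}.
\item Negligible sites produce the Airy sheet. Here we follow the route of \cite{CH,DNV,DV}, from the correlation kernel to the line ensemble and then to the sheet. We give short direct proofs of each step that are uniform in the environment.
\end{itemize}

Convergence in the site direction is proved for finitely many blocks at a time. We do not treat geodesics, the right edge of the array, or the discrete-time dynamics of \cite{As}.

\paragraph{Organisation of the paper.}
Section \ref{prel} states the known results that we use. Section \ref{est} proves the uniform estimates, and Section \ref{airy} treats negligible sites. Section \ref{class} proves Theorem \ref{main}, Corollary \ref{lind} and Theorem \ref{random}. Section \ref{init} proves Theorem \ref{initial}.

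\section{Queues and non-intersecting paths}\label{prel}

The first statement collects the theorems of Burke and Loynes; see \cite{Ke,Lo}.

\begin{prop}\label{burke}
Let the arrivals $A$ be Poisson of rate $r<\min_I a_x$ and independent of the clocks. The product of the geometric laws $\Pb(\eta_x=j)=(1-r/a_x)(r/a_x)^j$ is invariant. In equilibrium the departures are Poisson of rate $r$. If $A$ is two-sided with $A(0)=0$, then
\[
\inf_s\,[A(s)+d_I(s,t)]=A(t)-Q(t),
\]
where $Q(t)$ is the number of particles in $I$ in the stationary process.
\end{prop}

\begin{prop}\label{melon}
Let $p=|I|$. There is a process of partitions $\lambda_1(t)\ge\dots\ge\lambda_p(t)$, $t\ge0$, built from the clocks, with the following properties.
\begin{enumerate}
\item It starts from the empty partition and jumps from $\lambda$ to $\lambda+\square$ at rate $s_{\lambda+\square}(a)/s_\lambda(a)$. Here $s_\lambda(a)$ is the Schur polynomial in the rates of the block.
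\item For $0\le s\le t$, the value $d_I(s,t)$ is unchanged if the clocks are replaced by $\lambda_1,\dots,\lambda_p$, in this order. Moreover, $d_I(0,t)=\lambda_p(t)$.
\end{enumerate}
\end{prop}

The process is the queueing form of the Robinson--Schensted correspondence, and its law was found by O'Connell \cite{OC}. The second property is \cite[Proposition 4.1]{DOV}. It is applied to the paths $-\mathsf P_x$, after their jumps, which occur at distinct times, have been replaced by short linear ramps.

Schur polynomials are symmetric, and time $0$ is arbitrary. Hence \emph{the law of $\cS_I$ does not depend on the order of the sites.} By translating and reversing time, we also see that $\cS_I(u+c,v+c)$ and $\cS_I(-v,-u)$ have the law of $\cS_I$, up to the convention at jump times. Finally, switching two paths where they meet gives the quadrangle inequality
\begin{equation}\label{quad}
\cS_I(u,v)+\cS_I(u',v')\ge\cS_I(u,v')+\cS_I(u',v),\qquad u\le u',\ v\le v'.
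\end{equation}

The points $\lambda_i(t)+p-i$ form a determinantal process with correlation kernel
\begin{multline}\label{ker}
K(t_1,x_1;t_2,x_2)=-\mathbf 1_{t_1<t_2,\,x_1\le x_2}\frac{(t_2-t_1)^{x_2-x_1}}{(x_2-x_1)!}\\
+\frac1{(2\pi\mathrm i)^2}\oint\oint\frac{z^{x_1}e^{-t_1z}}{w^{x_2+1}e^{-t_2w}}\prod_{k\in I}\frac{a_k-w}{a_k-z}\,\frac{dz\,dw}{w-z}.
\end{multline}
The contours are disjoint and lie outside each other. The $z$-contour encloses the rates, and the $w$-contour encloses $0$; compare \cite{BF}. For distinct rates, \eqref{ker} is the Eynard--Mehta formula for the biorthogonal functions
\[
\frac{a_k^xe^{-ta_k}}{\prod_{l\ne k}(a_k-a_l)}\qquad\text{and}\qquad[w^x]\ e^{tw}\prod_{l\ne k}(w-a_l).
\]
The general case follows by continuity.

The parabolic Airy line ensemble $\cA_1>\cA_2>\cdots$ \cite{PS,CH} consists of continuous curves. Its values form a determinantal process with kernel
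\begin{equation}\label{airyker}
-\mathbf 1_{v_1<v_2}\frac{e^{-(\xi_1-\xi_2)^2/(4(v_2-v_1))}}{\sqrt{4\pi(v_2-v_1)}}+\frac1{(2\pi\mathrm i)^2}\int\!\!\int\frac{e^{z^3/3-v_1z^2-\xi_1z}}{e^{w^3/3-v_2w^2-\xi_2w}}\,\frac{dz\,dw}{z-w}.
\end{equation}
Here $z$ runs upwards along the rays of argument $\pm\pi/4$, and $w$ runs upwards along those of argument $\pm3\pi/4$. The process $\cA_1(v)+v^2$ is stationary, integrable and ergodic \cite{PS,CS}.

For a family of curves, write
\[
\cA[(z,k)\to v]=\sup_{z=t_k\le\dots\le t_0=v}\ \sum_{i\le k}\big(\cA_i(t_{i-1})-\cA_i(t_i)\big).
\]
We use the following properties of the Airy sheet $\cL_1$, from \cite[Sections 1 and 8]{DOV}.

\begin{prop}\label{sheet}
The function $\cL_1$ is continuous, and its law is invariant under $(u,v)\mapsto(u+c,v+c)$. It can be coupled with $\cA$ so that $\cL_1(0,\cdot)=\cA_1$ and, almost surely, for all rational $u>0$, $v$ and $v'$,
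\[
\cL_1(u,v')-\cL_1(u,v)=\lim_{k\to\infty}\Big(\cA\big[(-\sqrt{k/(2u)},k)\to v'\big]-\cA\big[(-\sqrt{k/(2u)},k)\to v\big]\Big).
\]
Also, $\cL_\tau$ has the law of $\tau^{1/3}\cL_1(\tau^{-2/3}\cdot,\tau^{-2/3}\cdot)$.
\end{prop}

\section{Estimates uniform in the environment}\label{est}

We drop the subscript $I$, and often $n$. For real $w$ put
\[
r=\rho e^{w/L},\qquad\bar w=L(e^{w/L}-1),\qquad\psi(w)=\bar w^2\sum_x\frac{\theta_x}{1-b_x\bar w}.
\]
Expanding each summand around $\rho$ gives the exact identity
\begin{equation}\label{taylor}
\sum_x\frac r{a_x-r}=M+(r-\rho)T+L\psi(w).
\end{equation}

Let $w_2<w_1$. Put $\rho_j=\rho e^{w_j/L}$ and $z=\rho_1/\rho_2$, and suppose that $\rho_1<\min a_x$. Integrating \eqref{taylor} in $w$ gives
\begin{multline}\label{key}
\log\Big[z^{-d(s,t)}e^{(\rho_1-\rho_2)(t-s)}\prod_x\frac{a_x-\rho_1}{a_x-\rho_2}\Big]\\
=(w_1-w_2)\,\cS(u,v)+\int_{w_2}^{w_1}\big(2\bar w(v-u)-\psi(w)\big)\,dw.
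\end{multline}

\begin{prop}\label{bounds}
Let $\sigma=\sigma_n\ge\max(\Theta_n^{1/3},L_n^{-1})$ be a bounded sequence.
\begin{enumerate}
\item[(a)] There are random variables $Z_n\ge0$, with $\E e^{Z_n/4}$ bounded by an absolute constant, such that for all $u$ and $v$,
\[
\cS_n(u,v)\le\sigma Z_n+8\sigma\log(2+\sigma^{-2}|v|)-\frac{|u-v|}{8\sigma}.
\]
\item[(b)] Fix $R$. There are random $\delta_n$, bounded in probability, such that every $v\in[-R,R]$ has a point $u$ with $|u-v|\le\delta_n$ and $\cS_n(u,v)\ge-\delta_n$. If $\sigma_n\to0$, then $\delta_n\to0$ in probability.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Replacing $L$ by $\sigma L$ replaces $\cS(u,v)$ by $\sigma^{-1}\cS(\sigma^2u,\sigma^2v)$, and $\Theta$ by $\Theta/\sigma^3$. So we may assume that $\sigma=1$. Then $L\ge1$, $\Theta\le1$ and $b_x\le1$.

Take $(w_2,w_1)$ to be $(0,\frac14)$ or $(-\frac14,0)$. On these intervals $|\bar w|\le\frac12$. Hence $\rho_1<\min a_x$ and $0\le\psi\le\Theta$. The integral $\int2\bar w\,dw$ is at least $\frac1{32}$ in the first case and at most $-\frac1{32}$ in the second.

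Start the block at a time $s_0$ in equilibrium with current $\rho_1$, and count arrivals and departures from $s_0$. Let $Q$ be the initial number of particles. By \eqref{var},
\begin{equation}\label{ineq}
D(t)\le Q+A(s)+d(s,t),\qquad s_0\le s\le t.
\end{equation}
The variables $Q$ and $A$ are independent of each other and of the clocks. They satisfy
\[
\E z^{-Q}=\prod_x\frac{a_x-\rho_1}{a_x-\rho_2},\qquad\E z^{-A(s)}=e^{-(\rho_1-\rho_2)(s-s_0)}.
\]
It follows that the bracket in \eqref{key} is at most $\E[N(t)\mid\mathsf P]$, where
\[
N(t)=z^{-D(t)}e^{(\rho_1-\rho_2)(t-s_0)}.
\]

By Proposition \ref{burke}, $D$ is a Poisson process. So $N$ is a martingale of mean one with independent multiplicative increments. Over a time interval of length $2L^2/\rho$, such an increment has second moment
\[
\exp\big(2L^2\rho^{-1}\rho_1(1-z^{-1})^2\big)\le C.
\]
By Doob's inequality, the supremum of $N$ over any such interval has expectation at most $C$.

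Combine the two choices of $(w_2,w_1)$ and let $s_0\to-\infty$. For each $j\in\mathbb Z$ we obtain
\[
\E\sup_{u\in\R,\ v\in[j,j+1]}\exp\Big(\tfrac14\cS(u,v)+\tfrac1{32}|u-v|\Big)\le C.
\]
Summing over $j$ with weights $(1+|j|)^{-2}$ proves (a).

(b) Let $A$ be an independent two-sided Poisson process of rate $\rho$. Put $W(u)=(\rho s-A(s))/L$ and $H=\cS W$. By Proposition \ref{burke}, $\E H(v)=0$, and $H$ has the same increments in law as $W$. Both are centred Poisson processes of variance $2$ per unit length, with jumps of size $1/L\le\sigma$.

By (a) and translation invariance, $\E(H(v)-W(v))_+\le C\sigma$. The mean of $H(v)-W(v)$ is zero, so $\E|H(v)-W(v)|\le C\sigma$. Therefore $\sup_{|v|\le R}|H-W|$ is bounded in probability. If $\sigma\to0$ it tends to zero, because $H$ and $W$ are then asymptotically equicontinuous.

For $|v|\le R$ choose $u$ with $W(u)+\cS(u,v)\ge H(v)-\sigma$. By (a),
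\[
\frac{|u-v|}{8\sigma}\le W(u)-H(v)+\sigma\big(Z+1+8\log(2+\sigma^{-2}R)\big).
\]
The supremum of $W(u)-W(v)-|u-v|/(16\sigma)$ over $u\in\R$ and $|v|\le R$ is bounded in probability. So $|u-v|=O(\sigma)$ in probability, uniformly in $v$. The inequality $\cS(u,v)\ge H(v)-W(u)-\sigma$ now gives (b).
\end{proof}

Consider a single site with $b_x\to\beta>0$ and $L\to\infty$. Donsker's theorem gives
\[
\frac{\rho t-\mathsf P_x(0,t]}{L}\to B(u)-\frac{2u}\beta,\qquad t=\frac{2L^2u}{\rho}.
\]
The horizontal shift $\rho T/(2L^2)$ tends to $\beta^2/2$, and $M/L\to\beta$. So the kernel of this site converges to the Brownian line of strength $\beta$. Passing to the limit, we see that Proposition \ref{bounds} also holds for finite products of Brownian lines, with $\sigma^3\ge\sum\beta_i^3$.

\begin{lem}\label{op}
Let the kernels $\cK_n$ satisfy (a) and (b), and let $f_n$ and $g_n$ be tame.
\begin{enumerate}
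\item The sequence $\cK_nf_n$ is tame. For all $R,\epsilon>0$ there is $R'$ such that, with probability at least $1-\epsilon$ for large $n$, the supremum defining $\cK_nf_n$ on $[-R,R]$ may be restricted to $|u|\le R'$.
\item If $f_n-g_n\to0$ locally uniformly in probability, then so does $\cK_nf_n-\cK_ng_n$.
\item If $\sigma_n\to0$ and $f_n\Rightarrow f$, then $\cK_nf_n-f_n\to0$ locally uniformly in probability.
\end{enumerate}
\end{lem}

\begin{proof}
By (a), for every small $\epsilon>0$ there are $C_n$, bounded in probability, such that
\[
f_n(u)+\cK_n(u,v)\le C_n+2\epsilon|v|-\Big(\frac1{8\sigma}-\epsilon\Big)|u-v|.
\]
By (b), on $[-R,R]$ we have $\cK_nf_n\ge\inf_{|u|\le R+\delta_n}f_n(u)-\delta_n$. These two bounds prove part 1, and part 2 follows from it.

If $\sigma\to0$, the same bounds show that all near-maximisers $u$ lie within $o(1)$ of $v$. On this range $\cK_n\le o(1)$, by (a). Together with (b) and the asymptotic equicontinuity of $f_n$, this proves part 3.
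\end{proof}

\section{Convergence to the Airy sheet}\label{airy}

\begin{prop}\label{dust}
If $L\to\infty$, $\Theta_n\to\tau>0$ and $\max_x b_x\to0$, then $\cS_n\to\cL_\tau$ in distribution, locally uniformly on $\R^2$.
\end{prop}

By rescaling we may take $\tau=1$. With $\lambda$ as in Proposition \ref{melon}, define
\[
\cA^n_i(v)=\frac{\rho t-M-\lambda_{p+1-i}(t)}{L},\qquad t=T+\frac{2L^2v}{\rho}.
\]
Then $\cA^n_1=\cS_n(0,\cdot)$. Note that $\sum b_x^2\ge\Theta/(\max b_x+L^{-1})\to\infty$. So $p\to\infty$ and $\rho T/L^2\to\infty$, and each curve is eventually defined on any given compact set.

\begin{lem}\label{fdd}
The finite-dimensional distributions of $\cA^n$ converge to those of $\cA$.
\end{lem}

\begin{proof}
In \eqref{ker} put $t_j=T+2L^2v_j/\rho$ and $x_j=\rho t_j-M-L\xi_j$. Multiply the kernel by $L$ and by the conjugating factor $\rho^{x_2-x_1}e^{-\rho(t_2-t_1)}$. By the local limit theorem for the Poisson distribution, the first term converges to the first term of \eqref{airyker}.

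In the double integral, open the $z$-contour to the rays from $\rho$ of argument $\pm\pi/4$. Open the $w$-contour to the rays from $\rho$ of argument $\pm3\pi/4$. The exponential factors allow this, and the singularity at $z=w=\rho$ is integrable.

Write $w=\rho(1+\zeta/L)$. Let $e^{E(\zeta)}$ be the function $e^{tw}w^{-x}\prod(a_k-w)$ divided by its value at $\rho$, with $E(0)=0$. By \eqref{taylor},
\[
E'(\zeta)=\frac1{1+\zeta/L}\Big[-\zeta^2\sum_k\frac{\theta_k}{1-b_k\zeta}+2v\zeta+\xi\Big].
\]
Hence $E(\zeta)\to-\zeta^3/3+v\zeta^2+\xi\zeta$ locally uniformly.

It remains to dominate the integrand. On each of the four rays $\zeta=re^{\mathrm i\phi}$ we have $\cos2\phi=0$ and $\cos3\phi=-\cos\phi$. Therefore
\[
\frac{d}{dr}\operatorname{Re}E=\frac{r^2\cos\phi}{|1+\zeta/L|^2}\Big[\sum_k\theta_k\frac{1+b_kr^2/L}{|1-b_k\zeta|^2}+\frac{2v}L\Big]+O(|\xi|).
\]
The sum is at least $\frac12\Theta\min(1,(L\max b_k)^{-1})$. This is much larger than $1/L$, so the term $2v/L$ is negligible. We also have
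\[
(1+r^2/L^2)(1+b^2r^2)\le(1+br^2/L)\big(1+r^2(L^{-2}+b^2)\big).
\]
So the first term of the derivative has the sign of $\cos\phi$. Its size is at least $cr^2/(1+\epsilon_n^2r^2)$, where $\epsilon_n^2=L^{-2}+\max b_k^2\to0$.

For bounded $v$ and $\xi$, and large $n$, it follows that $|e^{-E}|\le Ce^{-r}$ on the right rays and $|e^{E}|\le Ce^{-r}$ on the left rays. By dominated convergence, the kernel converges to \eqref{airyker}, locally uniformly in $\xi_1,\xi_2$.

The point processes at finitely many times therefore converge vaguely. Their largest points are bounded above in probability, by Proposition \ref{bounds}(a). Hence the ordered points converge. The $i$-th of these points is $\cA_i^n(v)-(i-1)/L$.
\end{proof}

\begin{lem}\label{unif}
The convergence $\cA^n\to\cA$ holds in distribution, locally uniformly.
\end{lem}

\begin{proof}
It suffices to show that $G=\cA^n_1+\dots+\cA^n_k$ is asymptotically equicontinuous for each $k$. This function increases linearly between downward jumps of size $1/L$.

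\emph{A comparison.} Condition on $\lambda$ up to a stopping time $v_1$, and on its value at a later fixed time $v_2$. The total jump rate of $\lambda$ is constant, and the individual rates telescope. So the times at which the cells of the skew shape are added are uniformly distributed, subject to increasing along rows and columns.

Now also condition on the times in the first $p-k$ rows. The remaining times are uniform on the corresponding set for the last $k$ rows alone, conditioned on an increasing event. That set is a sublattice of a cube. By the FKG inequality \cite{KR}, the conditioning makes the times stochastically larger. Without the conditioning, the unordered times are an i.i.d.\ uniform sample.

Thus, on $[v_1,v_2]$, the function $G$ dominates a bridge with the same endpoints whose jumps occur at independent uniform times. When the endpoint values are bounded, the number of these jumps is $2kL^2(v_2-v_1)+O(L)$.

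Fix $R$, $\epsilon$ and a grid of mesh $\delta$ in $[-R,R+1]$ containing $-R$, $R$ and $R+1$. Let $\mathcal E$ be the event that $|G|\le C_0$ on the grid and that consecutive grid values differ by less than $\epsilon$. By Lemma \ref{fdd} and the continuity of $\cA$, we have $\Pb(\mathcal E)\to1$ as $n\to\infty$, then $\delta\to0$, then $C_0\to\infty$.

\emph{Downward excursions.} Apply the comparison on each cell of the grid, together with the Dvoretzky--Kiefer--Wolfowitz inequality. For large $n$, the probability that $\mathcal E$ holds and $G$ falls $\epsilon$ below its chord on some cell is at most $C\delta^{-1}e^{-\epsilon^2/(2k\delta)}$.

\emph{Upward excursions.} Let $v_1$ be the first time in $[-R,R]$ at which $G$ exceeds its value at the preceding grid point by $3\epsilon$. Apply the comparison with $v_2=R+1$. Suppose that $|G|\le C_0$ at that grid point and at $R+1$.

Up to the next grid point, the bridge has mean displacement $O(\delta)$ and variance $O(\delta)$. For small $\delta$, therefore, the next grid value is at least $G(v_1)-2\epsilon$ with conditional probability at least $\frac12$. In that case $\mathcal E$ fails. Hence $\Pb(v_1\le R)\le3\Pb(\mathcal E^c)$.
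\end{proof}

\begin{proof}[Proof of Proposition \ref{dust}]
By Lemma \ref{unif} and the symmetries of $\cS_n$, each of $\cS_n(u,\cdot)$ and $\cS_n(\cdot,v)$ converges to a shifted copy of $\cA_1$. By \eqref{quad}, the increments of $\cS_n(u,\cdot)$ for $|u|\le R$ lie between those for $u=-R$ and $u=R$. The same holds in the other variable. So $\cS_n$ is tight, with continuous limits.

Pass to a subsequence along which $(\cA^n,\cS_n)\to(\cA,\cS)$. Couple $\cL_1$ with $\cA$ as in Proposition \ref{sheet}.

Call a function $F$ \emph{quasi-convex} if $F(v_2)\le\max(F(v_1),F(v_3))$ whenever $v_1<v_2<v_3$. For $u>0$, we claim that
\[
F_n(v)=\cS_n(u,v)-\cA^n[(z,k)\to v],\qquad v\ge z,
\]
is quasi-convex. By Proposition \ref{melon}, $\cS_n(u,v)$ is, up to an additive constant, a last passage value across $\cA^n$ from a fixed point of the curve $p$.

Take an optimal path $\pi$ from that point to $v_2$. If $\pi$ reaches the curve $k$ by time $z$, it meets an optimal path from $(z,k)$ to $v_1$. Otherwise it meets an optimal path from $(z,k)$ to $v_3$. Switching the two paths where they meet gives $F_n(v_2)\le F_n(v_1)$ in the first case and $F_n(v_2)\le F_n(v_3)$ in the second. This proves the claim.

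Quasi-convexity is preserved by limits and by adding constants. Let $n\to\infty$, and then let $k\to\infty$ with $z=-\sqrt{k/(2u')}$. We find that
\[
F(v)=\cS(u,v)-\cL_1(u',v)
\]
is quasi-convex for all rational $u,u'>0$.

Both $\cS(u,v)+(v-u)^2$ and $\cL_1(u',v)+(v-u')^2$ have the law of the stationary process $\cA_1(v)+v^2$. Hence $F(v)=2(u-u')v+o(|v|)$ along the integers, almost surely. If $u>u'$, letting $v_1\to-\infty$ shows that $F$ is nondecreasing. If $u<u'$, letting $v_3\to\infty$ shows that $F$ is nonincreasing.

Let $u'\to u$ from both sides. It follows that $\cS(u,v)-\cL_1(u,v)$ does not depend on $v$. Averaging over $v$ and using ergodicity shows that this difference is zero. So $\cS=\cL_1$ on $(0,\infty)\times\R$. Both laws are invariant under diagonal shifts, and therefore they agree on $\R^2$.
\end{proof}

In particular, $\cL_\tau$ inherits the bounds of Proposition \ref{bounds}. By Lemma \ref{op}, in the setting of Proposition \ref{dust}, $f_n\Rightarrow f$ implies $\cS_nf_n\Rightarrow\cL_\tau f$ for independent data. The same holds for $\tau=0$, by part 3 of that lemma.

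\section{Proof of the classification}\label{class}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Existence.} Put $g=\cL_\tau f\in\mathcal U$. Let $K\le K'$ both tend to infinity. The product $\ell_{K+1}\cdots\ell_{K'}$ satisfies Proposition \ref{bounds} with $\sigma\to0$. By part 3 of Lemma \ref{op},
\[
\ell_{K+1}\cdots\ell_{K'}\,g-g\to0.
\]
The products $\ell_1\cdots\ell_K$ satisfy the same proposition with bounded $\sigma$. By part 2 of the lemma, the sequence in \eqref{def} is Cauchy in probability, locally uniformly. Its terms are continuous and tame, so the limit lies in $\mathcal U$.

\emph{Part 1.} Choose $K_n\to\infty$ so slowly that the $K_n$ strongest sites have total $\theta$-mass tending to $\sum\beta_i^3$. For fixed $K$, reorder the sites so that the weakest come first. Then
\[
\cS_n\overset d=\mathcal B_n^K\,\mathcal M_n^K\,\mathcal D_n.
\]
The three factors are independent. They correspond to the sites of rank at most $K$, of rank in $(K,K_n]$, and of rank above $K_n$.

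The block of $\mathcal D_n$ has mass tending to $\tau$. Its largest strength is at most $(\Theta_n/K_n)^{1/3}\to0$. So $\mathcal D_nf_n\Rightarrow\cL_\tau f$, by Section \ref{airy}. By Donsker's theorem and Lemma \ref{op},
\[
\mathcal B_n^K\mathcal D_nf_n\Rightarrow\ell_1\cdots\ell_K\cL_\tau f.
\]

The mass of the block of $\mathcal M_n^K$ tends to $\sum_{i>K}\beta_i^3$. Apply parts 3 and 2 of Lemma \ref{op} along arbitrary sequences $K,n\to\infty$ with $K\le K_n$. This shows that
\[
\mathcal B_n^K\mathcal M_n^K\mathcal D_nf_n-\mathcal B_n^K\mathcal D_nf_n\to0
\]
locally uniformly in probability, as $n\to\infty$ and then $K\to\infty$. Together with \eqref{def}, this proves part 1. The argument applies to several inputs at once.

\emph{Part 2.} Let $V$ be a compact interval, and suppose that $\{u_0\}\times V\subset\mathbb D_\omega$. We first claim that for each $\delta>0$,
\begin{equation}\label{low}
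\inf_{v\in V}\ \sup_{|u-u_0|\le\delta}\cS_n(u,v)\quad\text{is bounded below in probability.}
\end{equation}
If $\tau>0$, the function $\mathcal D_n(u_0,\cdot)$ is tame, and part 1 of Lemma \ref{op} gives the claim.

If $\tau=0$, take $K$ so large that $\frac12\sum_{i\le K}\beta_i^2>u_0-\min V$. Then $\mathcal B_n^K(u_0,\cdot)$ is bounded in probability on $V$. The mass of the remaining sites is small for large $K$. By Proposition \ref{bounds}(b), with probability close to one there is $u$ with
\[
|u-u_0|\le\delta,\qquad(\mathcal M_n^K\mathcal D_n)(u,u_0)\ge-\delta.
\]
This proves \eqref{low}.

Put $f_{u_0}(u)=-\Lambda|u-u_0|$. Combine \eqref{low} with Proposition \ref{bounds}(a). For large $\Lambda$, with probability close to one, the supremum defining $\cS_nf_{u_0}$ on $V$ may be restricted to $|u-u_0|\le2\delta$.

Now let $U\times V$ be a compact rectangle in $\mathbb D_\omega$. Choose $u_-$ slightly to the left of $U$ and $u_+$ slightly to its right. Take $\delta$ so small that the intervals $[u_\pm-2\delta,u_\pm+2\delta]$ miss $U$. By \eqref{quad}, with probability close to one, the increments on $V$ of all the functions $\cS_n(u,\cdot)$, $u\in U$, lie between those of $\cS_nf_{u_-}$ and $\cS_nf_{u_+}$.

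These two functions have continuous limits, by part 1. So $\cS_n$ is asymptotically equicontinuous in $v$, uniformly in $u\in U$. By reflection the same holds with the variables exchanged. Together with \eqref{low} and the upper bound, this gives tightness on $\mathbb D_\omega$, with continuous limits.

Finally, equicontinuity and the restriction to $|u-u_0|\le2\delta$ show that $\cS_nf_{u_0}(v)-\cS_n(u_0,v)\to0$ in probability, as $n\to\infty$ and then $\Lambda\to\infty$. This identifies the limit.

\emph{Part 3.} Let the arrivals be Poisson, of rate $\rho$ at negative times and of rate $\rho_1=\rho e^{w/L}$ at positive times. Then
\[
f_n(u)=\frac{\rho s-A(s)}{L}\Rightarrow f_w.
\]
At time zero the block is in equilibrium with current $\rho$, and contains $Q$ particles. Moreover,
\[
L\,\cS_nf_n(0)=\rho T-M+Q-D(T).
\]

Put $z=\rho_1/\rho$. Weighting by $z^Q$ turns the initial law into the equilibrium with current $\rho_1$. Under that law $D$ is Poisson, so
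\[
\E z^{Q-D(T)}=e^{-(\rho_1-\rho)T}\prod_x\frac{a_x-\rho}{a_x-\rho_1}.
\]
By \eqref{taylor}, this says that $\log\E e^{w\cS_nf_n(0)}=\int_0^w\psi$.

Under \eqref{par}, uniformly for small $w$,
\[
\psi(w)\to\tau w^2+\sum_i\frac{\beta_i^3w^2}{1-\beta_iw}.
\]
For small $w$ the variables $e^{w\cS_nf_n(0)}$ are uniformly integrable, by Proposition \ref{bounds}(a). This proves \eqref{LK}.

The Taylor coefficients of \eqref{LK} give $\tau+\sum\beta_i^3$ and all the power sums $\sum\beta_i^k$ with $k\ge4$. These determine $\omega$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lind}]
Sufficiency is Proposition \ref{dust}. Conversely, suppose that $\cS_n\to\cL_\tau$. By Lemma \ref{op}, $\cS_nf_w\Rightarrow\cL_\tau f_w$. Along any subsequence satisfying \eqref{par}, the variables $\cS^\omega f_w(0)$ and $\cL_\tau f_w(0)$ therefore have the same law. By \eqref{LK}, $\omega=(\tau;0)$.
\end{proof}

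\begin{proof}[Proof of Theorem \ref{random}]
We verify \eqref{par} for each block. Note that $\Pb(q_0>y)\sim ca_*^\alpha y^{-\alpha}$ as $y\to\infty$.

If $\alpha>3$, then $\E q_0^3<\infty$. The strong law gives $\Theta\to t_j-t_{j-1}$ and $\max b_x\to0$ almost surely.

If $\alpha=3$, the weak law for variables with tails of index one gives
\[
\frac{\sum q_x^3}{ca_*^3N\log N}\to t_j-t_{j-1}\quad\text{in probability.}
\]
Both $\max q_x^3$ and $\sum q_x^2$ are $O(N)$ in probability. So the same two limits hold in probability.

If $\alpha<3$, then $N\,\Pb(b_0>y)\to y^{-\alpha}$. Hence the points $(x/N,b_x)$ converge to $\Pi$ on the range of times in question. Since $q^2\le q^3+1$ and $N/L^3\to0$, Karamata's theorem gives
\[
\limsup_{N\to\infty}N\,\E[\theta_0;\,b_0\le\epsilon]\le C\epsilon^{3-\alpha}.
\]
So \eqref{par} holds in distribution, jointly over the blocks. The limit has $\tau=0$, and $\beta$ is given by the marks of $\Pi$. Apply Skorokhod's representation theorem and then Theorem \ref{main}.
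\end{proof}

\section{General initial condition}\label{init}

\begin{proof}[Proof of Theorem \ref{initial}]
The rates are bounded, so there are sites arbitrarily far to the left whose clocks are silent during $(0,t]$. Hence \eqref{var} gives
\begin{equation}\label{hvar}
h(y,t)=\max_{x<y}\big[h(x+1,0)-d_{\iv{x,y-1}}(0,t)\big].
\end{equation}

For $x<y$ and $t\ge0$, define
\[
\cK_y\big(u(x,0),u(y,t)\big)=\frac{\rho t-M_{\iv{x,y-1}}-d_{\iv{x,y-1}}(0,t)}{L},
\]
and let $\cK_y=-\infty$ elsewhere. Then \eqref{hvar} reads
\[
\bar h(y,t)=\cK_y\tilde f_L(u(y,t)),
\]
where $\tilde f_L$ interpolates the values $\bar h(x+1,0)+b_x$ at the points $u(x,0)$. The mesh of these points is $O(L^{-2})$, and $b_x=O(L^{-1})$. So $\tilde f_L\Rightarrow f$.

\emph{Upper bound.} Let $x'=\lfloor L^{5/2}\rfloor$, and let $y$ be $x'$ or one of the $y_j$. Put $\sigma=\Theta(y)^{1/3}\ge cL^{-1/6}$. Repeat the proof of Proposition \ref{bounds}(a), with \eqref{ineq} replaced by
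\[
D(t)\le\sum_{x\le k<y}\eta_k+d_{\iv{x,y-1}}(0,t).
\]
By \eqref{var} this holds for all $x<y$ at once, with the same process $D$.

The only change is that $\psi$ is now summed over $\iv{x,y-1}$. This block has mass at most $\Theta(y)+C|u(x,0)|/L$. So $\cK_y$ satisfies (a) with an additional term
\[
\frac{C|u|}{\sigma^2L}\le CL^{-2/3}|u|.
\]
This term can be absorbed into the initial data without affecting their tameness or their limit.

\emph{Lower bound.} The kernel $\cK_{x'}$ also satisfies (b), with $\sigma\to0$. To see this, run the process in equilibrium with current $\rho$. Let $W$ be its rescaled initial height, and let $H$ be its rescaled height at the site $x'$. Then $H$ has mean zero and Poisson increments. The function $W$ is a sum of independent centred geometric variables. It converges to Brownian motion, because $\operatorname{Var}\eta_x=\rho a_x/(a_x-\rho)^2$.

The upper bound gives $\E(H(v)-W(v))_+\to0$ for each $v$. The rest of the proof of (b) is unchanged.

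\emph{Conclusion.} Define $g_L(u(x',t))=\bar h(x',t)$ for $t\ge0$, and $g_L=-\infty$ elsewhere. Part 3 of Lemma \ref{op} gives $g_L\Rightarrow f$. This function is independent of the clocks at the sites $x\ge x'$.

Now take $y=y_j$ in \eqref{hvar}. The terms with $x\ge x'$ have $|u(x,0)|\ge cL^{1/2}$. By the upper bound, their contribution to $\bar h(y_j,t_j)$ tends to $-\infty$ in probability. The terms with $x<x'$ combine to $\cS_{\iv{x',y_j-1}}\,g_L$, with the clocks shifted by $T(x')$, evaluated at $u(y_j,t_j)$.

Passing to subsequences, we may assume that $y_1\le\dots\le y_k$. Set $y_0=x'$ and $\tau_0=0$. Apply Theorem \ref{main} successively to the blocks $\iv{y_{j-1},y_j-1}$, whose parameters converge to $(\tau_j-\tau_{j-1};0)$. The independence of the increments of $\cL$ and its composition law \cite{DOV} identify the limit.
\end{proof}

\begin{thebibliography}{99}
\bibitem{As} T. Assiotis, On some integrable models in inhomogeneous space, arXiv preprint, 2023.
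\bibitem{AN} T. Assiotis and M. F. Nyamundanda, Non-colliding space-time inhomogeneous Markov chains, arXiv:2606.27261.
\bibitem{BBP} J. Baik, G. Ben Arous and S. P\'ech\'e, Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices, Ann. Probab. 33 (2005).
\bibitem{BFL} I. Benjamini, P. A. Ferrari and C. Landim, Asymmetric conservative processes with random rates, Stochastic Process. Appl. 61 (1996).
\bibitem{BLSZ} E. Bisi, Y. Liao, A. Saenz and N. Zygouras, Non-intersecting path constructions for TASEP with inhomogeneous rates and the KPZ fixed point, Comm. Math. Phys. 402 (2023).
\bibitem{BF} A. Borodin and P. L. Ferrari, Anisotropic growth of random surfaces in $2+1$ dimensions, Comm. Math. Phys. 325 (2014).
\bibitem{BP} A. Borodin and S. P\'ech\'e, Airy kernel with two sets of parameters in directed percolation and random matrix theory, J. Stat. Phys. 132 (2008).
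\bibitem{CH} I. Corwin and A. Hammond, Brownian Gibbs property for Airy line ensembles, Invent. Math. 195 (2014).
\bibitem{CS} I. Corwin and X. Sun, Ergodicity of the Airy line ensemble, Electron. Commun. Probab. 19 (2014).
\bibitem{DNV} D. Dauvergne, M. Nica and B. Vir\'ag, Uniform convergence to the Airy line ensemble, Ann. Inst. Henri Poincar\'e Probab. Stat. 59 (2023).
\bibitem{DOV} D. Dauvergne, J. Ortmann and B. Vir\'ag, The directed landscape, Acta Math. 229 (2022).
\bibitem{DV} D. Dauvergne and B. Vir\'ag, The scaling limit of the longest increasing subsequence, arXiv:2104.08210.
\bibitem{Di} E. Dimitrov, Airy wanderer line ensembles, arXiv preprint, 2024.
\bibitem{ElK} N. El Karoui, Tracy--Widom limit for the largest eigenvalue of a large class of complex sample covariance matrices, Ann. Probab. 35 (2007).
\bibitem{EJS} E. Emrah, C. Janjigian and T. Sepp\"al\"ainen, Optimal-order exit point bounds in exponential last-passage percolation via the coupling technique, Probab. Math. Phys. 4 (2023).
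\bibitem{Ev} M. R. Evans, Bose--Einstein condensation in disordered exclusion models and relation to traffic flow, Europhys. Lett. 36 (1996).
\bibitem{GTW} J. Gravner, C. Tracy and H. Widom, A growth model in a random environment, Ann. Probab. 30 (2002); Fluctuations in the composite regime of a disordered growth model, Comm. Math. Phys. 229 (2002).
\bibitem{JR} K. Johansson and M. Rahman, On inhomogeneous polynuclear growth, Ann. Probab. 50 (2022).
\bibitem{KR} S. Karlin and Y. Rinott, Classes of orderings of measures and related correlation inequalities I, J. Multivariate Anal. 10 (1980).
\bibitem{Ke} F. P. Kelly, Reversibility and Stochastic Networks, Wiley, 1979.
\bibitem{KPS} A. Knizel, L. Petrov and A. Saenz, Generalizations of TASEP in discrete and continuous inhomogeneous space, Comm. Math. Phys. 372 (2019).
\bibitem{Kr} J. Krug, Phase separation in disordered exclusion models, Braz. J. Phys. 30 (2000).
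\bibitem{KF} J. Krug and P. A. Ferrari, Phase transitions in driven diffusive systems with random rates, J. Phys. A 29 (1996).
\bibitem{Lo} R. M. Loynes, The stability of a queue with non-independent inter-arrival and service times, Proc. Cambridge Philos. Soc. 58 (1962).
\bibitem{MQR} K. Matetski, J. Quastel and D. Remenik, The KPZ fixed point, Acta Math. 227 (2021).
\bibitem{MR} K. Matetski and D. Remenik, Exact solution of TASEP and variants with inhomogeneous speeds and memory lengths, Electron. J. Probab. 30 (2025).
\bibitem{NQR} M. Nica, J. Quastel and D. Remenik, One-sided reflected Brownian motions and the KPZ fixed point, Forum Math. Sigma 8 (2020).
\bibitem{OC} N. O'Connell, A path-transformation for random walks and the Robinson--Schensted correspondence, Trans. Amer. Math. Soc. 355 (2003).
\bibitem{OV} G. Olshanski and A. Vershik, Ergodic unitarily invariant measures on the space of infinite Hermitian matrices, Amer. Math. Soc. Transl. Ser. 2, 175 (1996).
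\bibitem{Pe} L. Petrov, PushTASEP in inhomogeneous space, Electron. J. Probab. 25 (2020).
\bibitem{PS} M. Pr\"ahofer and H. Spohn, Scale invariance of the PNG droplet and the Airy process, J. Stat. Phys. 108 (2002).
\bibitem{Ra} E. M. Rains, A mean identity for longest increasing subsequence problems, arXiv preprint, 2000.
\bibitem{We} R. R. Weber, The interchangeability of $\cdot/M/1$ queues in series, J. Appl. Probab. 16 (1979).
\end{thebibliography}

\end{document}
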